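\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{Pairing instability of periodic rows and lattices of vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A steady periodic row of vortices in a plane ideal fluid is expected to break up by the pairing of neighbours. This is classical for point vortices, and it has been proved for the explicit Kelvin--Stuart family. We show that every cat's eye flow with the usual two reflection symmetries has a purely growing mode for every Floquet multiplier other than $1$, whatever its amplitude and its vorticity profile. Vortex patches are allowed. We obtain the same conclusion for rows and lattices of separated vortices of any size whose vorticity is symmetric decreasing in one direction. We also prove the coalescence instability for chains of magnetic islands, with no up-down symmetry. In each case we make the Misio{\l}ek index negative by a modulated translation of the vortices.
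\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

When a shear layer rolls up, it forms a periodic row of vortices whose streamlines are Kelvin's cat's eyes. Neighbouring vortices then merge in pairs, and the experiments of Winant--Browand~\cite{WB} showed that this is how a mixing layer grows. The accepted explanation is that the steady row is linearly unstable under perturbations of twice its period. For point vortices this is a classical computation~\cite[\S156]{Lamb}, and Tkachenko~\cite{Tk} found the corresponding instability of the square lattice. For vortices of finite size it was studied by asymptotic and numerical methods, notably by Kelly~\cite{Kelly} and Pierrehumbert--Widnall~\cite{PW}. The same stream functions describe chains of magnetic islands in a plasma, where the phenomenon is known as the coalescence instability of Finn--Kaw~\cite{FK}.

Proofs are scarce, because the linearized equation at a non-parallel flow does not reduce to an ODE. Friedlander--Vishik--Yudovich~\cite{FVY} treated certain cat's eye flows close to rapidly oscillating shear flows. Lin~\cite{LinCMP} gave a general criterion, which requires an auxiliary operator to have no kernel and an odd number of negative eigenvalues. Cao-Labora--Colombo--Dolce--Ventura~\cite{CCDV} recently proved, with computer assistance, that the Taylor--Green vortex is unstable.

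The strongest result on pairing is due to Liao--Lin--Zhu~\cite{LLZ}. They proved that Stuart's solutions~\cite{Stuart}
\begin{equation}\label{stuart}
\psi=\log(\cosh y+\epsilon\cos x),\qquad 0<\epsilon<1,
\end{equation}
are linearly unstable under all multi-periodic and modulational perturbations, and they proved the coalescence instability for the same family. Their analysis uses the explicit formula \eqref{stuart}, and it uses the monotone dependence of the vorticity on $\psi$ through the theory of \cite{LZ}. To our knowledge it has remained open whether pairing is a property of cat's eye flows in general, or whether some profile or amplitude can suppress it.

Our approach comes from a different problem. To find conjugate points along the Kolmogorov flows $\cos mx\cos ny$, Le Brigant--Preston~\cite{LBP} made the Misio{\l}ek index negative using test functions of the form $\cos x$ plus small corrections. Such a function translates the cells by an amount that varies from one column to the next. We use the same index and the same kind of variation, but we choose the modulation so that no formula for the flow is needed.

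\subsection{Contributions}

We prove that pairing occurs for every cat's eye flow with the usual two reflection symmetries, in a channel or in the plane. There is a purely growing mode for every Floquet multiplier $\zeta\neq1$, with no smallness assumption and no sign condition on the vorticity profile (Theorem~\ref{rows}). This extends the instability theorems of \cite{LLZ} for the Euler equation from one explicit family to the whole class.

We next prove the same for rows and doubly periodic arrays of separated vortices, assuming only that the vorticity is symmetric decreasing in one direction (Theorem~\ref{arrays}). This covers rectangular lattices of corotating vortices and square checkerboards, with cores of any size. Finally we prove the coalescence instability for island chains that need not be up-down symmetric (Theorem~\ref{islands}).

All the instability statements concern the linearized equations. For the Euler equation we do not remove the up-down symmetry.

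\subsection{Outline}

In Section~\ref{background} we describe the flows, recall the Misio{\l}ek index, and state a criterion that turns a negative direction of the index into a growing mode. In Section~\ref{main} we prove the three theorems and give examples. The criterion is proved in Section~\ref{principle}, and Section~\ref{open} lists some remaining questions. No computer calculation is used.

\section{Background}\label{background}

\subsection{Periodic steady flows}\label{flows}

Let $M$ be the channel $\R\times[-b,b]$, the cylinder $\R\times(\R/2b\Z)$, or the plane, for which we put $b=\infty$. Let $\psi\colon M\to\R$ be $\ell$-periodic in $x$ and constant on each wall, with $\nabla\psi$ Lipschitz. The velocity is $u=\nabla^\perp\psi=(-\psi_y,\psi_x)$, its flow is $\Phi_t$, and the vorticity is $\omega=\Delta\psi$. We write
$$Lf=u\cdot\nabla f=\{\psi,f\}=\psi_xf_y-\psi_yf_x.$$
A trajectory is \emph{closed} if it is nonconstant, periodic and contractible. It is \emph{passing} if $\Phi_T(p)=p\pm(\ell,0)$ for its points $p$ and some $T>0$.

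We call $\psi$ a \emph{steady flow} if, in the sense of distributions,
\begin{equation}\label{steady}
\nabla\omega=-\nu\,\nabla\psi,\qquad \nu=V\,dx\,dy+\sum_i c_i\,dt|_{\Gamma_i},
\end{equation}
where the signed measure $\nu$ is $\ell$-periodic and invariant under $\Phi_t$. Here $V$ is a bounded function, the $c_i$ are constants, and the $\Gamma_i$ are closed trajectories, finitely many per period, each carrying its time measure $dt$. In the plane we require that $V\to0$ as $|y|\to\infty$.

If $\omega=\Upsilon(\psi)$ with $\Upsilon$ Lipschitz, then $V=-\Upsilon'(\psi)$ and there are no curves $\Gamma_i$. A curve $\Gamma_i$ accounts for a jump of the vorticity, as on the boundary of a patch. Equation \eqref{steady} can be rewritten as
\begin{equation}\label{jacobi}
-\Delta\psi_x=\nu\psi_x,\qquad -\Delta\psi_y=\nu\psi_y.
\end{equation}

\subsection{Floquet modes}

Fix $\zeta\in\C$ with $|\zeta|=1$ and $\zeta\neq1$. Let $\cH_\zeta$ be the space of functions which satisfy $\phi(x+\ell,y)=\zeta\phi(x,y)$, belong to $H^1$ on one period, and vanish on the walls. Integrals of periodic quantities are taken over one period. Since $\zeta\ne1$, we have $\|\phi\|_{L^2}\le C_\zeta\|\phi_x\|_{L^2}$. Hence $\cH_\zeta$ is a Hilbert space for the inner product $\langle\phi,\chi\rangle=\int\nabla\phi\cdot\nabla\bar\chi$. The words \emph{even} and \emph{odd} refer to the variable $y$ unless we say otherwise.

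A \emph{purely growing mode with multiplier $\zeta$} is a nonzero $\phi\in\cH_\zeta$ such that $\Delta\phi$ is a measure and, for some $\lambda>0$,
\begin{equation}\label{linear}
\lambda\Delta\phi+\diver(u\,\Delta\phi)+\diver(\omega\nabla^\perp\phi)=0
\end{equation}
in the sense of distributions. This says that $e^{\lambda t}\phi$ is the stream function of a solution of the linearized Euler equation. For the modes we construct, $\Delta\phi$ is an $L^2$ function plus a measure on the curves $\Gamma_i$, which represents the displacement of the patch boundaries. Pairing is the case $\zeta=-1$.

\subsection{The Misio{\l}ek index and an instability criterion}\label{index}

The Misio{\l}ek index is the quadratic form
$$MI(\phi)=\int|\nabla\phi|^2-\int|\phi|^2\,d\nu.$$
Suppose $\omega=\Upsilon(\psi)$ is smooth on a compact surface, and $MI(Lf)<0$ for some smooth $f$ vanishing on the boundary. Then the corresponding geodesic of area-preserving diffeomorphisms has a conjugate point; see \cite{Mis} and \cite[\S2.3]{LBP}.

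The restriction to Poisson brackets $\phi=Lf$ is essential, and we keep track of it by averaging along trajectories. The operators $U_t\phi=\phi\circ\Phi_{-t}$ form a strongly continuous unitary group on the space $L^2_\zeta(|\nu|)$ of functions with multiplier $\zeta$. Let $P$ be the orthogonal projection onto its fixed vectors. By the mean ergodic theorem,
$$\cM_\lambda=\lambda\int_0^\infty e^{-\lambda t}U_t\,dt$$
converges strongly to $P$ as $\lambda\to0^+$. So if $\phi$ is continuous, then $P\phi$ is the time average of $\phi$ on almost every closed or passing trajectory. On a passing trajectory this average is zero, because $\zeta\ne1$. Following Lin~\cite{LinCMP}, we set
$$Q(\phi)=MI(\phi)+\int|P\phi|^2\,d\nu=\int|\nabla\phi|^2-\int|\phi-P\phi|^2\,d\nu.$$

\begin{proposition}\label{criterion}
Let $\psi$ be a steady flow with $\psi$ and $\nu$ even. Suppose that $Q(\phi)>0$ for every nonzero odd $\phi\in\cH_\zeta$, and that $Q(\phi_*)<0$ for some even $\phi_*\in\cH_\zeta$. Then there is a purely growing mode with multiplier $\zeta$.
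\end{proposition}

No assumption is made on the sign of $\nu$, on the kernel of $Q$, or on the parity of its index. The proof is in Section~\ref{principle}.

\subsection{Remark on the link with magnetic equilibria}\label{mhd}

A smooth steady flow also defines a static equilibrium of ideal incompressible magnetohydrodynamics, with magnetic field $\nabla^\perp\psi$. A displacement $\nabla^\perp f$ of the plasma obeys the linearized equation $\Delta f_{tt}=L(\Delta+V)Lf$, which conserves
$$\int|\nabla f_t|^2+MI(Lf).$$
By the energy principle~\cite{BFKK,LMP}, this equation has exponentially growing solutions as soon as $MI(Lf)<0$ for one smooth $f$ vanishing on the walls.

\section{Main results}\label{main}

The first two theorems use the following property of a vortex row:
\begin{equation}\tag{A}\label{A}
\psi(x,-y)=\psi(x,y),\qquad \psi_y(x,y)>0\quad\text{for }0<y<b.
\end{equation}
Thus the fluid moves to the left above the axis and to the right below it.

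We record two consequences of \eqref{A}. First, $\nabla\psi\neq0$ at $|\nu|$-almost every point, so \eqref{steady} determines $\nu$, and $\nu$ is even. Second, all critical points of $\psi$ lie on the lines $y=0$ and $y=\pm b$. Sard's theorem on these lines shows that the critical values form a null set, and Fubini's theorem shows that the critical levels have zero area. A bounded trajectory in the plane that lies on a noncritical level is closed.

\begin{lemma}\label{odd}
Assume \eqref{A}, and suppose that $|\nu|$-almost every point lies on a closed or passing trajectory. Then $Q(\phi)>0$ for every nonzero odd $\phi\in\cH_\zeta$.
\end{lemma}

\begin{proof}
The reflection $y\mapsto-y$ reverses the flow. A closed trajectory must meet one of the fixed lines of this reflection, since $x$ is strictly monotone away from them. It is therefore its own mirror image, and continuous odd functions average to zero on it. By density $P\phi=0$ for all odd $\phi$, so $Q(\phi)=MI(\phi)$.

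Let $\chi$ be smooth with multiplier $\zeta$, and supported in a closed substrip of $0<y<b$. Testing the second equation of \eqref{jacobi} against the periodic function $|\chi|^2/\psi_y$ gives
$$MI(\chi)=\int\psi_y^2\,\big|\nabla(\chi/\psi_y)\big|^2.$$
The restriction of an odd $\phi\in\cH_\zeta$ to $0<y<b$ is an $H^1$ limit of such functions. By Fatou's lemma,
$$MI(\phi)\ge2\int_{0<y<b}\psi_y^2\,\big|\nabla(\phi/\psi_y)\big|^2.$$
If the right side vanishes, then $\phi$ is a constant multiple of the periodic function $\psi_y$. Since $\zeta\neq1$, this forces $\phi=0$.
\end{proof}

It remains to find an even negative direction. For a cat's eye flow we place the origin at a saddle between two eyes, and assume
\begin{equation}\tag{B}\label{B}
\psi(-x,y)=\psi(x,y),\qquad \psi(x,0)\le\psi(0,0).
\end{equation}
The eye between two consecutive such saddles may contain any number of smaller eyes.

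\begin{theorem}\label{rows}
Let $\psi$ be a steady flow in the channel or the plane which satisfies \eqref{A} and \eqref{B} and is not a function of $y$ alone. In the plane, assume also that $\psi\to\infty$ as $|y|\to\infty$ and that $\psi_x$ is in $H^1$ on one period. Then for every $\zeta\ne1$ with $|\zeta|=1$ there is a purely growing mode with multiplier $\zeta$. In particular, for every $N\ge2$ there are at least $N-1$ independent growing modes of period $N\ell$.
\end{theorem}

\begin{proof}
Let $E_*=\psi(0,0)$. By \eqref{A} and \eqref{B}, an interior level set $\{\psi=E\}$ with $E>E_*$ consists of two periodic graphs over the $x$-axis, and these are passing trajectories. On the lines $x\in\ell\Z$ we have $\psi\ge E_*$, with equality only at stagnation points. Hence a noncritical level with $E<E_*$ consists of closed trajectories, and Lemma~\ref{odd} applies. Moreover every closed trajectory meets the axis, so $\psi\le E_*$ on it. It therefore lies in a single strip $j\ell<x<(j+1)\ell$.

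We translate the $j$th eye horizontally by $\zeta^j$. That is, we define
\begin{equation}\label{test}
h=\zeta^j\psi_x=\zeta^j\{\psi,y\}\qquad\text{for } j\ell\le x\le(j+1)\ell.
\end{equation}
By \eqref{B} and periodicity, $\psi_x$ vanishes on the lines $x\in\ell\Z$. It also vanishes on the walls. Thus $h$ is continuous, even, and belongs to $\cH_\zeta$. Along a closed trajectory $h$ is a constant multiple of $dy/dt$, so $Ph=0$. Testing the first equation of \eqref{jacobi} against $\psi_x$ now gives
$$Q(h)=MI(h)=MI(\psi_x)=0.$$

Suppose that $Q\ge0$ on all even functions. Then $h$ is a minimizer, so it is $Q$-orthogonal to every even function. By parity it is also $Q$-orthogonal to every odd function. As $Ph=0$, this means that $-\Delta h=\nu h$. The function $w=h-\psi_x$ solves the same equation, and
$$w=0\quad\text{for }0<x<\ell,\qquad w=(\zeta-1)\psi_x\quad\text{for }\ell<x<2\ell.$$

Remove the walls and the curves $\Gamma_i$ from $M$, and let $D$ be the component containing the line $x=\ell$. On $D$, both $w$ and $\psi_x$ satisfy $|\Delta v|\le C|v|$. A solution of this inequality which vanishes on an open subset of a connected domain vanishes identically~\cite[Theorem 17.2.6]{Ho}. Applying this first to $w$ and then to $\psi_x$, we get $\psi_x=0$ on $D$. If there are no curves $\Gamma_i$, then $\psi$ is a function of $y$ alone, contrary to hypothesis. Otherwise $\partial D$ contains some $\Gamma_i$, on which $dy/dt=\psi_x=0$. This is impossible for a closed trajectory.

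Hence $Q$ is negative on some even function, and Proposition~\ref{criterion} gives the growing mode. For the last statement, let $\zeta$ run through the nontrivial $N$th roots of unity.
\end{proof}

The last step is Jacobi's observation that a null direction with a corner cannot be a minimizer. The idea of cutting a translation mode at its zeros, so that its averages over trapped orbits still vanish, goes back to Lin's work on one-dimensional BGK waves in a collisionless plasma~\cite{LinBGK}.

\begin{example}
The flows \eqref{stuart} satisfy the hypotheses, with $V=2(1-\epsilon^2)e^{-2\psi}$. This recovers the multi-periodic and modulational instability of \cite{LLZ}. In the channel, let $\beta=\pi/2b$ and $\mu^2=k^2+\beta^2$, with $k>0$ and $\mu b<\pi$. Then
$$\psi=-\cos\mu y+a\cos kx\cos\beta y$$
satisfies \eqref{A} and \eqref{B} for $0<a\le\mu\beta^{-1}\sin\mu b$, because $\sin\mu y/\sin\beta y$ decreases on $(0,b]$.

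More generally, let $\Delta\psi=\Upsilon(\psi)$ in the channel, with any $\Upsilon\in C^1$. If $\psi$ has the same value on both walls and is smaller inside, then \eqref{A} follows from the method of moving planes~\cite{BN}, and only \eqref{B} has to be checked.
\end{example}

When the vortices are separated from each other we can dispense with \eqref{B}. We say that a steady flow in the plane or the cylinder is an \emph{array of separated vortices} if
$$\omega=\omega_0+\sum_{i}\omega_i,$$
where $\omega_0$ is a constant and the $\omega_i$ are nonzero even functions supported in pairwise disjoint closed topological discs $C_i$. The family is assumed to be nonempty and $\ell$-periodic, with finitely many members per period. In the plane we take $\omega_0=0$. On the cylinder, $\omega_0$ is the uniform background seen in the frame that rotates with the lattice.

\begin{theorem}\label{arrays}
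Let $\psi$ be an even array of separated vortices, in the plane or the cylinder, such that $\omega$ is nonincreasing in $y$ for $0<y<b$. Then for every $\zeta\ne1$ with $|\zeta|=1$ there is a purely growing mode with multiplier $\zeta$.
\end{theorem}

\begin{proof}
The function $\psi_y$ is superharmonic for $0<y<b$, is not identically zero, and vanishes at $y=0$. On the cylinder it also vanishes at $y=b$. In the plane $\omega\ge0$, and $\psi_y$ tends to $\frac1{2\ell}\int\omega>0$ as $y\to\infty$. The maximum principle gives \eqref{A} in both cases, and then $\omega_y=-\nu\psi_y$ shows that $\nu\ge0$.

The support of $\nu$ is invariant and is contained in the union of the discs $C_i$. So $\nu$-almost every trajectory is closed and stays in one disc, and Lemma~\ref{odd} applies.

Choose the numbering so that $\omega_0\int\omega_1\le0$. This is possible on the cylinder because $\omega$ has mean zero. Put
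$$\tilde\omega(x,y)=\sum_{j\in\Z}\zeta^j\omega_1(x-j\ell,y).$$
By Fourier analysis, there is an even function $\Psi$ with multiplier $\zeta$, in $H^2$ on one period, such that $\Delta\Psi=\tilde\omega$. It satisfies $\int|\nabla^2\Psi|^2=\int\omega_1^2$.

For $s\in\{x,y\}$ let $h_s=\partial_s\Psi\in\cH_\zeta$. Let $g_s$ be equal to $\zeta^j\partial_s\psi$ on $C_1+(j\ell,0)$, and to zero elsewhere. By \eqref{steady} we have $-\Delta h_s=\nu g_s$. Also $Pg_s=0$, since $\psi_x=dy/dt$ and $\psi_y=-dx/dt$ average to zero on closed trajectories. Therefore
$$\int g_s\,\overline{(h_s-Ph_s)}\,d\nu=\int g_s\bar h_s\,d\nu=\int|\nabla h_s|^2.$$
Expanding the inequality $\int|h_s-Ph_s-g_s|^2\,d\nu\ge0$, we obtain
$$Q(h_s)\le\int|g_s|^2\,d\nu-\int|\nabla h_s|^2.$$
Using \eqref{steady} once more,
$$\int\big(|g_x|^2+|g_y|^2\big)\,d\nu=\int_{C_1}|\nabla\psi|^2\,d\nu=\int\omega_1\Delta\psi=\int\omega_1^2+\omega_0\int\omega_1.$$
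Adding the two inequalities gives
\begin{equation}\label{trace}
Q(h_x)+Q(h_y)\le\omega_0\int\omega_1\le0.
\end{equation}

The function $h_y$ is odd. It is nonzero, since $\omega_1$ is supported in a disc and so depends on $y$. Thus $Q(h_y)>0$ by Lemma~\ref{odd}, and \eqref{trace} gives $Q(h_x)<0$. As $h_x$ is even, Proposition~\ref{criterion} completes the proof.
\end{proof}

Inequality \eqref{trace} is a version of Earnshaw's theorem in electrostatics: the energy costs of translating a vortex in the two coordinate directions cannot both be positive.

\begin{example}
Theorem~\ref{arrays} applies to every steady row of disjoint smooth patches of the form $\{|y|<a(x)\}$ with positive uniform vorticity, the configuration computed by Saffman--Szeto~\cite{SS}. The patches in one period need not be equal.

On the cylinder it applies to rectangular lattices of corotating vortices with symmetric decreasing cores. This extends Tkachenko's instability to cores of finite size. It also applies to square checkerboards with such cores, taking the $x$-axis along a diagonal, so that the positive vortices lie on $y=0$ and the negative ones on $y=b$.
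\end{example}

For magnetic islands we do not need Proposition~\ref{criterion}, so the up-down symmetry can be dropped. On the other hand, the test function must now be the Poisson bracket of a smooth function. We obtain it from \eqref{test} by two small corrections.

\begin{theorem}\label{islands}
Let $\psi$ be a smooth steady flow in the channel with $\Delta\psi=\Upsilon(\psi)$ and $\Upsilon$ smooth. Suppose that $\psi$ is even in $x$ and is not a function of $y$ alone. Assume that
\begin{enumerate}
\item[(i)] the function $\psi(0,\cdot)$ has exactly one critical point $y_0$ in $[-b,b]$, which is an interior nondegenerate minimum;
\item[(ii)] $\psi\le\psi(0,y_0)$ on some continuous $\ell$-periodic graph $y=\gamma(x)$ with $\gamma(0)=y_0$.
\end{enumerate}
Then for every $N\ge2$ there is a smooth $N\ell$-periodic function $f$, vanishing on the walls, with $MI(Lf)<0$. Hence, in the channel of length $N\ell$, the magnetic equilibrium $\nabla^\perp\psi$ is linearly unstable, and the geodesic generated by $\psi$ has a conjugate point.
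\end{theorem}

\begin{proof}
We work on $(\R/N\ell\Z)\times[-b,b]$, and write $E_*=\psi(0,y_0)$. Let $h=\psi_x$ for $0<x<\ell$ and $h=0$ elsewhere. Then $h\in H^1_0$. Integration by parts and \eqref{jacobi} give, for real $\chi\in H_0^1$,
\begin{equation}\label{cross}
MI(h,\chi)=\int_{-b}^b\psi_{xx}(0,y)\big(\chi(\ell,y)-\chi(0,y)\big)\,dy,
\end{equation}
where $MI(\cdot,\cdot)$ is the associated bilinear form. In particular $MI(h)=0$.

By unique continuation, $\psi_{xx}(0,\cdot)$ is not identically zero. Choose an interior point $y_1\ne y_0$ with $\psi_{xx}(0,y_1)\ne0$. Let $f_1=x\beta$, where $\beta\ge0$ is a bump function concentrated near $(0,y_1)$. On the line $x=0$ we have $Lf_1=-\psi_y\beta$, so $MI(h,Lf_1)\ne0$ by \eqref{cross}. Therefore
\begin{equation}\label{neg}
MI(h+\varepsilon Lf_1)<0
\end{equation}
for some small $\varepsilon$ of the appropriate sign.

We now approximate $h$ by Poisson brackets. Define $\theta_\pm$ by
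$$\theta_\pm(\psi(0,y))=y-y_0\qquad\text{for }\pm(y-y_0)>0,$$
and extend them smoothly to $(E_*,\infty)$. By (i), for $E$ near $E_*$ we have
$$|\theta_\pm(E)|\le C(E-E_*)^{1/2},\qquad|\theta_\pm'(E)|\le C(E-E_*)^{-1/2}.$$
Let $\eta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$ put
$$\Theta=\eta\big((\psi-E_*)/\delta^2\big)\,\theta_\pm(\psi),$$
with the sign $+$ above the graph of $\gamma$ and the sign $-$ below it. By (ii), $\Theta$ vanishes near this graph. So $\Theta$ is smooth and $L\Theta=0$.

Let $r$ be the distance to the set $\ell\Z\times\{y_0\}$, and let $\rho=\eta(r/K\delta)$. The constant $K$ is chosen, independently of $\delta$, so that $\psi(0,y)\ge E_*+2\delta^2$ whenever $|y-y_0|\ge K\delta$. The smooth function
$$g=\rho\,(y-y_0-\Theta)$$
vanishes on the walls. On the lines $x\in\ell\Z$ it vanishes together with its gradient, since there $\psi_x=0$, and $\Theta=y-y_0$ on the support of $\rho$. Hence the function $f_\delta$, equal to $g$ for $0<x<\ell$ and to $0$ elsewhere, belongs to $H^2\cap H^1_0$.

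We compute
$$Lg-\psi_x=(\rho-1)\psi_x+(y-y_0-\Theta)L\rho.$$
This is supported in the discs $r\le2K\delta$. On these discs $|\nabla\psi|\le C\delta$ and $|\psi-E_*|\le C\delta^2$, so
$$|\Theta|\le C\delta,\qquad|\nabla\Theta|\le C,\qquad|L\rho|\le C,\qquad|\nabla L\rho|\le C/\delta.$$
It follows that $Lg-\psi_x$ and its gradient are bounded uniformly in $\delta$, and are supported on a set of area $O(\delta^2)$. Thus $Lf_\delta\to h$ in $H^1$ as $\delta\to0$.

By \eqref{neg}, the function $f=f_\delta+\varepsilon f_1$ satisfies $MI(Lf)<0$ for small $\delta$. Smooth functions vanishing on the walls are dense in $H^2\cap H^1_0$, and $L\colon H^2\to H^1$ is continuous, so $f$ can be taken smooth. The two conclusions follow from Sections~\ref{mhd} and~\ref{index}.
\end{proof}

\section{The instability principle}\label{principle}

Here we prove Proposition~\ref{criterion}. The reduction to a family of operators depending on $\lambda$ is that of Lin~\cite{LinCMP}. These operators are not self-adjoint, which is why a parity condition appears in his criterion. They become self-adjoint after composition with the reflection, and we can then count eigenvalues on finite-dimensional truncations. We borrow this counting argument from the work of Lin--Strauss~\cite{LS} and Ben-Artzi~\cite{BA} on the Vlasov--Maxwell system. Comparing the indices of two blocks goes back at least to Grillakis~\cite{Gr}.

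\begin{proof}[Proof of Proposition~\ref{criterion}]
Put $\cM_0=P$. For $\lambda\ge0$ define an operator $K_\lambda$ on $\cH_\zeta$ by
$$\langle K_\lambda\phi,\chi\rangle=\int(\phi-\cM_\lambda\phi)\,\bar\chi\,d\nu,$$
so that $Q(\phi)=\langle(1-K_0)\phi,\phi\rangle$.

The restriction map $\cH_\zeta\to L^2_\zeta(|\nu|)$ is compact. This follows from Rellich's theorem, the trace theorem on the curves $\Gamma_i$, and, in the plane, the decay of $V$. The contractions $\cM_\lambda$ are strongly continuous in $\lambda\ge0$, and they tend strongly to the identity as $\lambda\to\infty$. Hence $K_\lambda$ is compact, is norm continuous in $\lambda\ge0$, and tends to $0$ in norm as $\lambda\to\infty$.

We first check that a nonzero solution of $\phi=K_\lambda\phi$ with $\lambda>0$ is a purely growing mode. The equation means that $\Delta\phi=(\cM_\lambda\phi-\phi)\nu$. Let $\chi$ be smooth and compactly supported in the interior of $M$. The invariance of $\nu$ and equation \eqref{steady} give, respectively,
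$$\int_M(\cM_\lambda\phi)(\lambda\chi-L\chi)\,d\nu=\lambda\int_M\phi\chi\,d\nu,\qquad\int_M\omega\{\phi,\chi\}=\int_M\phi\,L\chi\,d\nu.$$
The second identity is an integration by parts for smooth $\phi$, and it extends to $\cH_\zeta$ by density. Together they give
$$\int_M(\lambda\chi-L\chi)\,\Delta\phi=\int_M\phi\,L\chi\,d\nu=\int_M\omega\,\nabla^\perp\phi\cdot\nabla\chi,$$
which is \eqref{linear}.

Now let $R\phi(x,y)=\phi(x,-y)$. The reflection preserves $\nu$ and reverses the flow, so $RU_tR=U_{-t}$, and consequently $K_\lambda^*=RK_\lambda R$. Therefore
$$T_\lambda=R(1-K_\lambda)$$
is self-adjoint. The operator $K_0$ commutes with $R$. So if $\phi=\phi_e+\phi_o$ is the splitting into even and odd parts, then
$$\langle T_0\phi,\phi\rangle=Q(\phi_e)-Q(\phi_o).$$

On odd functions $Q$ is positive and is a compact perturbation of the squared norm, so it is coercive there. Let $W$ be the span of $\phi_*$ and the odd functions. Then $\langle T_0\phi,\phi\rangle\le-c\|\phi\|^2$ on $W$ for some $c>0$. By norm continuity, $T_{\lambda_0}$ is negative definite on $W$ for some $\lambda_0>0$. Choose $\lambda_1>\lambda_0$ with $\|K_{\lambda_1}\|<1$. Then $T_{\lambda_1}$ is positive definite on even functions.

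Take increasing sequences of finite-dimensional spaces $E_n$ of even functions and $O_n$ of odd functions, with $\phi_*\in E_n$, such that the union of the spaces $E_n\oplus O_n$ is dense. Let $\Pi_n$ be the orthogonal projection onto $E_n\oplus O_n$; it commutes with $R$. On this space the Hermitian operator $\Pi_nT_\lambda$ has at least $\dim O_n+1$ negative eigenvalues when $\lambda=\lambda_0$. It has at least $\dim E_n$ positive eigenvalues when $\lambda=\lambda_1$. One of its eigenvalues must therefore vanish at some $\lambda^{(n)}\in[\lambda_0,\lambda_1]$. This gives unit vectors $\phi_n$ with
$$\phi_n=\Pi_nK_{\lambda^{(n)}}\phi_n.$$

Along a subsequence, $\lambda^{(n)}\to\lambda\ge\lambda_0$ and $\phi_n$ converges weakly to some $\phi$. By compactness and norm continuity, the right side converges strongly to $K_\lambda\phi$. Hence $\|\phi\|=1$ and $\phi=K_\lambda\phi$.
\end{proof}

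\section{Other open questions}\label{open}

The main question left open is whether Theorem~\ref{rows} holds without the up-down symmetry, for instance for a row closer to one wall than to the other. Theorem~\ref{islands} supplies a negative direction in that situation. However, the growing mode will in general oscillate, so the search along the real axis in Section~\ref{principle} cannot find it. Some restriction on the arrangement of the vortices should be expected: for point vortices, the staggered street of von K\'arm\'an at its special spacing and the triangular lattice are linearly stable~\cite{Lamb,Tk}.

We also do not know whether \eqref{B} can be removed when the vortices are not separated. A positive answer would show that every steady flow in the channel satisfying \eqref{A} is either a shear flow or unstable on some multiple of its period.

Finally, Lin~\cite{LinIMRN} showed that growing modes of smooth steady flows in bounded domains lead to nonlinear instability of the velocity. It would be interesting to prove this for rows of patches in the plane, and to follow the unstable solutions far enough to see two vortices merge.

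\end{document}
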